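# Lie transport noise prevents blow-up of the 3D Navier–Stokes equations, on the torus and in no-slip domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Navier–Stokes equations with ordinary viscosity and Holm's Lie transport noise, on the torus or in any smooth bounded domain with no-slip boundary conditions. Given a compact set of data in a critical space, for example any ball of $H^1$, we construct finitely many smooth, time-independent noise fields for which the solution is global and regular with probability arbitrarily close to one. Without forcing, it also decays at any prescribed exponential rate. For this noise, such a result was known only with hyperviscosity and on the torus. Our theorem also holds for pure transport noise, where it was known only on the torus.

## 1. Introduction

Let $D$ be $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ or a smooth bounded domain in $\mathbb R^3$. We study
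$$du+\big[u\cdot\nabla u-\nu\Delta u-g\big]dt+\sum_{\xi\in\Xi}\Big[\xi\cdot\nabla u+\alpha\sum_j u^j\nabla\xi^j\Big]\circ dW^\xi+\nabla dp=0, \tag{1.1}$$
with $\operatorname{div}u=0$ and $u|_{\partial D}=0$. The case $\alpha=1$ is Holm's Lie transport (SALT) noise [13], which both transports and stretches vorticity. It conserves neither energy nor enstrophy. The case $\alpha=0$ is pure transport noise. On the torus we project onto mean-zero fields, as in [11]. For $\alpha=1$ this is equivalent to the vorticity equation with $u$ given by the Biot–Savart law.

### 1.1 Known results

The question is whether a suitable noise makes large solutions global with high probability.

- Flandoli and Luo [9], using Galeati's scaling limit [10], proved this on $\mathbb T^3$ for a noise that transports vorticity without stretching it. Their Appendix 2 explains why the method fails for $\alpha=1$, and they left that case open.
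- Agresti treated $\alpha=0$ on $\mathbb T^3$, first with hyperviscosity [1] and then with the Laplacian [2]. The data lie in balls of $H^r$, $r>1/2$, or of subcritical Besov spaces.
- Agresti, Butori and Luongo [3] treated $\alpha=1$ on $\mathbb T^3$ with $\Delta$ replaced by a stronger dissipation, such as $\Delta\log(1+|\nabla|)$. They also proved enhanced dissipation. The hyperviscosity is what controls the stretching in their proof.
- With a boundary, Zhao [16] obtained existence up to a prescribed finite time, for the noise of [9] in a periodic channel with Navier-slip conditions. That paper notes that the no-slip case requires a substantially different approach.

Under no-slip conditions even the local theory is delicate. Small transport noise can be treated by perturbation; see the discussion of open problems in [4].

### 1.2 Results

Let $\mathcal V$ be the smooth divergence-free fields with compact support in $D$ (with mean zero if $D=\mathbb T^3$). Let $H$ and $V$ be its closures in $L^2$ and $H^1$. Let $P$ be the orthogonal projection onto $H$, and $A=-P\Delta$ the Stokes operator. The space $H_r$ has norm $\|u\|_r=\|A^{r/2}u\|$, where $\|\cdot\|$ is the $L^2$ norm. Thus $V=H_1$ and $V'=H_{-1}$.

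For $p\ge4$, let $X_p$ be the space of $u\in H$ with
$$\|u\|_{X_p}^p=\int_0^\infty\|(1+sA)^{-1}u\|_1^p\,ds<\infty,\qquad\text{and put}\quad X=X_4,\quad Y=X_{10}.$$
On the torus this is the $B^{1-2/p}_{2,p}$ norm. The space $X$ is scaling-critical and contains $H_{1/2}$.

A *noise* is a finite family $\Xi$ in $\mathcal V$, each member having its own independent Brownian motion. Put
$$G_\xi u=-P\Big(\xi\cdot\nabla u+\alpha\sum_ju^j\nabla\xi^j\Big),\qquad S_\Xi=\frac12\sum_{\xi\in\Xi}G_\xi^2,\qquad \langle B(u,v),\varphi\rangle=-\int v\cdot(u\cdot\nabla\varphi).$$
The operator $G_\xi$ is bounded $V\to H$ and, by integration by parts, $H\to V'$. We understand (1.1) in its Itô form
$$du=\big[-\nu Au+S_\Xi u-B(u,u)+g\big]dt+\sum_{\xi\in\Xi}G_\xi u\,dW^\xi,\qquad u(0)=u_0. \tag{1.2}$$

For a bounded stopping time $\sigma$, a *solution on $[0,\sigma]$* is an adapted process satisfying (1.2) in $V'$, with paths in
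$$C([0,\sigma];H)\cap L^2(0,\sigma;V)\cap L^8(0,\sigma;L^4).$$
The last space is a Serrin class. A pair $(u,\tau)$ is a *maximal solution* if $u$ is a solution on $[0,\tau_n]$ for some $\tau_n\uparrow\tau$, and
$$\int_0^\tau\|u\|_{L^4}^8\,dt=\infty\quad\text{a.s. on }\{\tau<\infty\}. \tag{1.3}$$

In both theorems $\alpha\in\{0,1\}$, $\nu>0$, and $u_0,g$ are deterministic.

**Theorem A (local theory, noise of any size).** For every noise $\Xi$, every $u_0\in X$ and every $g\in L^{10}(\mathbb R_+;V')$, there is a unique maximal solution $(u,\tau)$. Every solution on an interval $[0,\sigma]$ has $\sigma<\tau$ and coincides with $u$. If $g$ is smooth on $[0,\infty)\times\overline D$, then almost surely
$$u\in C((0,\tau);V)\cap C((0,\tau);C^\infty(D)).$$

**Theorem B (main result).** Let $\mathcal K\subset X$ be compact, for instance any closed ball of $H_r$ with $r>1/2$. Let $R,\gamma,t_0>0$ and $\varepsilon\in(0,1)$. There is a noise $\Xi$ such that, for all $u_0\in\mathcal K$ and all $g$ with $\|g\|_{L^{10}(\mathbb R_+;V')}\le R$,
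$$\mathbb P(\tau=\infty)\ge1-\varepsilon.$$
If $g=0$, then moreover
$$\mathbb P\big(\tau=\infty\ \text{ and }\ \|u(t)\|_{L^4}\le e^{-\gamma t}\text{ for all }t\ge t_0\big)\ge1-\varepsilon.$$

Theorem B is new in three respects.

1. For $\alpha=1$ and $D=\mathbb T^3$, it settles the problem left open in [9] and removes the hyperviscosity from [3].
2. For both noises, it covers every smooth bounded domain with no-slip conditions, for all time.
3. It allows data of critical regularity.

As in the earlier works, the noise is designed and depends on the set of data and on $\varepsilon$. Ours occupies finitely many widely separated frequency shells, and we make no claim about a single shell. We do not treat the $L^q$-based classes of data in [2].

### 1.3 Method

We start from two observations of Goodair and Crisan [11]. First, the Lie operator maps gradients to gradients, so the inner Leray projection in $G_\xi^2$ can be dropped on any domain. This lets us compute the Itô corrector up to a wall. Second, the corrector cancels the quadratic variation up to a commutator with $\Delta$. In [11] the resulting velocity estimates close only on the torus, because $P$ destroys the no-slip condition. We show that the cancellation survives in the norms $X_p$.

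Consequently a fixed smooth noise, however strong, is of lower order in the $X_p$ estimate. On top of it we can add a rapidly oscillating noise of intensity $\delta\nu$, where **$\delta$ does not depend on the first noise**. This new layer acts as an extra viscosity $\delta\nu$. Finitely many layers therefore give any desired effective viscosity.

Each step is a scaling limit in the sense of [9, 10]. The use of high time integrability to get subcritical bounds in such limits comes from [1]. Raising a diffusivity scale by scale is the idea of reiterated homogenization, used for passive scalars in [5].

We take $\alpha=1$ until Section 8. The substitution $u(t)=\nu\tilde u(\nu t)$, $\xi=\sqrt\nu\,\tilde\xi$ reduces both theorems to $\nu=1$. The auxiliary linear equations will have viscosities $\nu\ge1$. All constants may depend on $D$.

## 2. Preliminaries

### 2.1 Function spaces

We use the following standard facts [15]. One has $H_2=V\cap H^2$ with equivalent norms, and $H_{1/2}\subset L^3$, $H_{3/4}\subset L^4$. The eigenfunctions of $A$ are bounded. The projection $P$ is bounded on $H^a$ for $a\ge0$. On $V$ we have $(\operatorname{curl}u,\operatorname{curl}\varphi)=\langle Au,\varphi\rangle$. Also
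$$\|B(u,v)\|_{-1}\le\|u\|_{L^4}\|v\|_{L^4},\qquad \|u\|_{L^4}\le C\|u\|^{1/4}\|u\|_1^{3/4}. \tag{2.1}$$
Green's formula and the trace inequality $\|h\|_{L^2(\partial D)}^2\le C\|h\|\,\|h\|_{H^1}$ give
$$|(w,A\varphi)|\le C\|w\|_{H^1}\|\varphi\|_1^{1/2}\|\varphi\|_2^{1/2}\qquad(w\in H\cap H^1,\ \varphi\in H_2). \tag{2.2}$$
Here $w$ need not vanish on $\partial D$.

Let $0<\mu_1\le\mu_2\le\cdots$ be the eigenvalues of $A$, and $P_n$ the projection onto the first $n$ eigenfunctions. Put
$$J_s=(1+sA)^{-1},\qquad Q_s=AJ_s^2,\qquad q_s(u)=(Q_su,u)=\|J_su\|_1^2 .$$
By the spectral theorem, $q_s(u)$ is nonincreasing in $s$, and
$$q_s(u)\le\min\big(\|u\|_1^2,\ s^{-1}\|u\|^2,\ s^{-2}\|u\|_{-1}^2\big),\qquad\int_0^\infty\|J_su\|_{r+1}^2\,ds=\|u\|_r^2. \tag{2.3}$$

**Lemma 1.** The embeddings $V\subset X_p\subset H$ and $H_{1/2}\subset X$ are continuous. We have $P_nu\to u$ in $X$, uniformly on compact sets. Moreover
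$$\|u\|_{L^4}\le C\|u\|_{X_p}^{p/8}\|u\|_1^{1-p/8}\qquad(p=4,6), \tag{2.4}$$
$$\|u\|_{L^4}\le C\|u\|_Y^{35/36}\|u\|_{-1}^{1/36},\qquad\|u\|_Y\le C\|u\|_1^{9/10}\|u\|_{-1}^{1/10}. \tag{2.5}$$

*Proof.* By (2.3), $\|u\|_{X_p}^p\le C\|u\|_1^{p-1}\|u\|_{-1}$. This gives $V\subset X_p$ and the last inequality.

Let $u_j$ be the spectral component of $u$ in $[4^j,4^{j+1})$. Monotonicity gives $s\,q_s(u)^{p/2}\le\|u\|_{X_p}^p$. Taking $s=4^{-j}$ yields $\|u_j\|_1\le5\cdot2^{2j/p}\|u\|_{X_p}$. Hence $\|u\|\le C\|u\|_{X_p}$, and
$$\|u_j\|_{3/4}\le C\min\big(2^{j(2/p-1/4)}\|u\|_{X_p},\ 2^{-j/4}\|u\|_1,\ 2^{7j/4}\|u\|_{-1}\big).$$
Summing over $j$ proves the two $L^4$ bounds.

For $H_{1/2}\subset X$, expand $\|u\|_X^4$ in eigenfunctions and use
$$\mu_i\mu_j\int_0^\infty(1+s\mu_i)^{-2}(1+s\mu_j)^{-2}ds\le\min(\mu_i,\mu_j)\le(\mu_i\mu_j)^{1/2}.$$
Finally, the operators $1-P_n$ are contractions on $X$ and tend strongly to zero by dominated convergence. ∎

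### 2.2 Commutator estimates

Fix $\xi\in\mathcal V$ and write $G=G_\xi$. Constants in this subsection depend on $\xi$. We have $Gu=P(\xi\times\operatorname{curl}u)$. Define
$$L\varphi=\varphi\cdot\nabla\xi-\xi\cdot\nabla\varphi .$$
For divergence-free $\varphi$ this equals $\operatorname{curl}(\xi\times\varphi)$. Thus $L$ maps $V\to H$ and $H_2\to V$, with no projection needed. Integration by parts gives
$$\langle Gu,\varphi\rangle=-(u,L\varphi)\qquad(u\in H,\ \varphi\in V). \tag{2.6}$$
Since $L\varphi\in H$, the projection drops out of the corrector:
$$\langle G^2u,\varphi\rangle=-(Gu,L\varphi)=\int(\xi\times\operatorname{curl}u)\cdot(\xi\cdot\nabla\varphi-\varphi\cdot\nabla\xi)\qquad(u,\varphi\in V). \tag{2.7}$$
This is the dual form of the identity in [11].

On $V$ we have $G=L+K$, where $Ku=-P((\nabla\xi+\nabla\xi^T)u)$. The operator $K$ is bounded on $H$ and from $V$ to $H\cap H^1$. Therefore
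$$\langle G^2u,u\rangle+\|Gu\|^2=(Gu,Ku)\le C\|u\|_1\|u\|. \tag{2.8}$$

**Lemma 2.** For $u,w\in V$ and $s,\eta>0$:

(a) $|(Q_su,Gu)|\le C\big(q_s(u)+\|Q_su\|\,\|u\|\big)$.

(b) $|q_s(Gu)+\langle G^2u,Q_su\rangle|\le C(s^{-1/2}+s^{-3/4})\|u\|_1^2$.

(c) $\|Gw\|_{-1}^2+\langle G^2w,A^{-1}w\rangle\le\eta\|w\|^2+C_\eta\|w\|_{-1}^2$.

(d) $(Gw,A^{-1}w)^2\le\|w\|_{-1}^2\big(\eta\|w\|^2+C_\eta\|w\|_{-1}^2\big)$.

*Proof.* Put $\mathcal R=AL-GA:H_2\to V'$. For $v,\varphi\in H_2$, (2.6) gives
$$\langle\mathcal Rv,\varphi\rangle=(\nabla Lv,\nabla\varphi)+(\nabla v,\nabla L\varphi).$$
The terms containing second derivatives of $v$ or $\varphi$ sum to $-\int\xi\cdot\nabla(\nabla v:\nabla\varphi)=0$. Hence
$$\|\mathcal Rv\|_{-1}\le C\|v\|_1,\qquad 2(Av,Lv)=\langle\mathcal Rv,v\rangle. \tag{2.9}$$
Drop the index $s$ and put $v=Ju$, so that $u=v+sAv$. Then $Gu=(1+sA)Lv+Kv-s\mathcal Rv$, that is,
$$JGu=Lv+J(Kv-s\mathcal Rv). \tag{2.10}$$

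(a) Pairing (2.10) with $Av$ gives
$$(Qu,Gu)=(Av,Lv)+(Qu,Kv)-\langle\mathcal Rv,sAJv\rangle .$$
Now use (2.9), $\|sAJv\|_1\le\|v\|_1$ and $\|v\|_1^2=q_s(u)$.

(b) By (2.7), the expression equals $(Gu,[Q,L]u+QKu)$. By (2.10),
$$[J,L]u=J\big(K(v-u)-s\mathcal Rv\big).$$
Since $\|v-u\|\le s^{1/2}\|u\|_1$ and $\|J\|_{V'\to H}\le s^{-1/2}$, we get $\|[J,L]u\|\le Cs^{1/2}\|u\|_1$. The identities $Q=s^{-1}(J-J^2)$ and $[J^2,L]=J[J,L]+[J,L]J$ then give
$$\|[Q,L]u\|\le Cs^{-1/2}\|u\|_1 .$$
Taking $w=Ku$ and $\varphi=J^2h$ in (2.2), for arbitrary $h\in H$, gives $\|QKu\|\le Cs^{-3/4}\|u\|_1$.

(c), (d) Put $\psi=A^{-1}w$. Then $A^{-1}Gw=L\psi-A^{-1}\mathcal R\psi$. So the left side of (c) equals
$$-(Gw,A^{-1}\mathcal R\psi)\le\|Gw\|_{-1}\|\mathcal R\psi\|_{-1}\le C\|w\|\,\|w\|_{-1}.$$
Also $|(Gw,\psi)|=|(A\psi,L\psi)|\le C\|w\|_{-1}^2$ by (2.9). ∎

### 2.3 The linear equation

For $\lambda\ge0$, let $U^\lambda_{\nu,\Xi}(u_0,f)$ denote the solution of
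$$du=[-\nu Au-\lambda u+S_\Xi u+f]dt+\sum_{\xi\in\Xi}G_\xi u\,dW^\xi,\qquad u(0)=u_0 .$$
Here $u_0\in L^2(\Omega;H)$ is $\mathcal F_0$-measurable and $f\in L^2(\Omega\times(0,T);V')$ is progressive. The filtration may be larger than that of the $W^\xi$. No constant below depends on the stochastic basis.

By (2.8), the equation is coercive and weakly monotone on $V\subset H\subset V'$. The variational theorem [14, Theorem 4.2.4] gives a unique solution in $L^2(\Omega;C([0,T];H)\cap L^2(0,T;V))$. It is the weak limit in $L^2(\Omega\times(0,T);V)$ of the Galerkin approximations. Uniqueness also holds up to stopping times. By (2.1), the same theorem applies when $f$ depends on $u$ through a globally Lipschitz map $L^4\to V'$.

We abbreviate $L^q(\Omega;L^r(0,T;E))$ to $L^q_\Omega L^r_tE$.

## 3. A maximal regularity estimate

Call a noise $Z$, possibly empty, *$\nu$-small* if for all $u\in V$
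$$\sum_{\zeta\in Z}\|G_\zeta u\|^2\le\frac{\nu}{220}\|u\|_1^2,\qquad\|S_Zu\|_{-1}\le\frac\nu{220}\|u\|_1 .$$

**Proposition 3.** For every noise $\Xi$ there is $\lambda_\Xi\ge0$, with $\lambda_\emptyset=0$, such that the following holds. If $p\in\{4,6,10\}$, $\nu\ge1$ and $Z$ is $\nu$-small, then $u=U^{\lambda_\Xi}_{\nu,\Xi\cup Z}(u_0,f)$ satisfies
$$\mathbb E\sup_{t\le T}\|u\|_{X_p}^p+\nu\,\mathbb E\int_0^T\|u\|_1^p\,dt\le C\,\mathbb E\Big(\|u_0\|_{X_p}^p+\nu^{1-p}\int_0^T\|f\|_{-1}^p\,dt\Big), \tag{3.1}$$
where $C$ is an absolute constant.

*Proof.* Write $\Phi(u)=\|u\|_{X_p}^p$ and $q_s=q_s(u)$. Put
$$I(u,h)=\int_0^\infty q_s^{p/2-2}(Q_su,h)^2\,ds.$$
Then
$$\Phi'(u)h=p\int_0^\infty q_s^{p/2-1}\langle h,Q_su\rangle\,ds,$$
$$\Phi''(u)[h,h]=p\int_0^\infty q_s^{p/2-1}q_s(h)\,ds+p(p-2)I(u,h).$$

*General bounds.* Since $(Q_su,Au)\ge(A^2J_s^3u,u)=-\frac12\partial_sq_s$, we have
$$\Phi'(u)Au\ge\|u\|_1^p. \tag{3.2}$$
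Next, $|\langle h,Q_su\rangle|\le\|J_sh\|\,\|J_su\|_2$ and $(Q_su,h)^2\le q_s(u)q_s(h)$. With (2.3) and Cauchy–Schwarz, these give
$$|\Phi'(u)h|\le p\|u\|_1^{p-1}\|h\|_{-1},\qquad\Phi''(u)[h,h]\le p(p-1)\|u\|_1^{p-2}\|h\|^2, \tag{3.3}$$
$$|\Phi'(u)h|^2\le p^2\Phi(u)I(u,h),\qquad I(u,h)\le\|u\|_1^{p-2}\|h\|^2. \tag{3.4}$$

*The small noise.* Since $p+p(p-1)/2\le55$, (3.3) gives
$$\Phi'(u)S_Zu+\frac12\sum_{\zeta\in Z}\Phi''(u)[G_\zeta u,G_\zeta u]\le\frac\nu4\|u\|_1^p. \tag{3.5}$$

*The fixed noise.* Let $G=G_\xi$ with $\xi\in\Xi$. Its contribution to the Itô drift of $\Phi$ is
$$\mathcal D_\xi=\frac p2\int_0^\infty q_s^{p/2-1}\big(q_s(Gu)+\langle G^2u,Q_su\rangle\big)ds+\frac{p(p-2)}2I(u,Gu).$$
By Lemma 2(b) and (2.3), the integral is at most
$$C\|u\|_1^{p-2}\int_0^\infty\min\big(\|u\|_1^2,s^{-1}\|u\|^2\big)(s^{-1/2}+s^{-3/4})\,ds\le C\big(\|u\|_1^{p-1}\|u\|+\|u\|_1^{p-1/2}\|u\|^{1/2}\big).$$
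By Lemma 2(a) and $\int_0^\infty\|Q_su\|^2ds\le\|u\|_1^2$,
$$I(u,Gu)\le C\Phi(u)+C\|u\|_1^{p-2}\|u\|^2 .$$
Young's inequality and $\|u\|^p\le C\Phi(u)$ now provide $\lambda_\Xi$ such that, for all three values of $p$,
$$\sum_{\xi\in\Xi}\big(|\mathcal D_\xi|+I(u,G_\xi u)\big)\le\tfrac18\|u\|_1^p+\lambda_\Xi\Phi(u). \tag{3.6}$$

*Conclusion.* Apply the finite-dimensional Itô formula to the Galerkin approximation in $P_nH$, on which $\Phi$ is a polynomial. The projections do no harm: for $u\in P_nH$,
$$\Phi'(u)P_nh=\Phi'(u)h,\qquad\Phi''(u)[P_nh,P_nh]\le\Phi''(u)[h,h].$$
The damping contributes $-p\lambda_\Xi\Phi$. The force contributes at most $\frac\nu8\|u\|_1^p+C\nu^{1-p}\|f\|_{-1}^p$. By (3.2)–(3.6),
$$d\Phi+\Big(\frac\nu2\|u\|_1^p+\lambda_\Xi\Phi\Big)dt\le C\nu^{1-p}\|f\|_{-1}^p\,dt+d\mathcal M,$$
where the local martingale $\mathcal M$ satisfies
$$d\langle\mathcal M\rangle\le p^2\Phi\,\big(\nu\|u\|_1^p+\lambda_\Xi\Phi\big)dt .$$
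After localization, taking expectations bounds $\mathbb E\int(\nu\|u\|_1^p+\lambda_\Xi\Phi)\,dt$ by the right side of (3.1). The Burkholder–Davis–Gundy (BDG) and Young inequalities then bound $\mathbb E\sup\Phi$.

The left side of (3.1), with an essential supremum, is convex and lower semicontinuous on $L^2(\Omega\times(0,T);V)$. So the bound passes to the weak limit. The essential supremum equals the supremum because $u$ is continuous in $H$ and $\Phi$ is lower semicontinuous on $H$. ∎

**Corollary 4.** For $0\le\lambda\le\lambda_\Xi$, the solution $u=U^\lambda_{\nu,\Xi\cup Z}(u_0,f)$ satisfies (3.1) with a constant $C_{\Xi,T}$ independent of the $\nu$-small noise $Z$. If $u_0=0$, then also
$$\|u\|_{L^4_\Omega L^\infty_tX_p}+\|u\|_{L^4_\Omega L^p_tV}\le C_{\Xi,T}\|f\|_{L^4_\Omega L^p_tV'}. \tag{3.7}$$
If $u_0=0$ and $f\in L^p_tV'$ almost surely, then $u\in L^\infty_tX_p\cap L^p_tV$ almost surely.

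*Proof.* For the first claim, apply Proposition 3 to $e^{-(\lambda_\Xi-\lambda)t}u$. This also gives (3.7) for $p=4$.

The rest is Lenglart's argument. Let $\mathcal U=\sup\|u\|_{X_p}^p+\int\|u\|_1^p$ and $\mathcal G=\int\|f\|_{-1}^p$. Switch $f$ off when its integral reaches $r$. The first claim gives
$$\mathbb P(\mathcal U>r)\le Cr^{-1}\mathbb E(\mathcal G\wedge r)+\mathbb P(\mathcal G\ge r).$$
For $p>4$, integration against $r^{4/p-1}dr$ proves (3.7). Letting $r\to\infty$ proves the last claim. ∎

## 4. One layer of oscillating noise

Let $d=\operatorname{dist}(\cdot,\partial D)$. For large $N$, choose $\chi\in C_c^\infty(D)$ with $\chi=1$ outside the strip $\Gamma_N=\{d\le2/N\}$ and $|\nabla^j\chi|\le CN^j$ for $j\le2$. On the torus take $\chi=1$ and $\Gamma_N=\emptyset$.

Let $\Lambda_N=\{k\in\mathbb Z^3:N\le|k|\le2N\}$. For $k\in\Lambda_N$, let $e$ run through an orthonormal basis of $k^\perp$, and put
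$$\zeta_{k,e}=\operatorname{curl}\Big(i\chi\,\frac{k\times e}{|k|^2}\,\mathrm e^{ik\cdot x}\Big)=z_{k,e}\,\mathrm e^{ik\cdot x},\qquad z_{k,e}=\chi e+i\nabla\chi\times\frac{k\times e}{|k|^2}.$$
Then $|z_{k,e}|\le C$, $|\nabla z_{k,e}|\le CN$, and $z_{k,e}=e$ outside $\Gamma_N$. For $\kappa>0$, let $Z_N^\kappa$ consist of the real and imaginary parts of all the fields
$$(3\kappa/\#\Lambda_N)^{1/2}\,\zeta_{k,e}.$$
These belong to $\mathcal V$.

**Lemma 5.** There are $C_0$ and a sequence $o_N\to0$, depending only on $D$, such that $Z=Z_N^\kappa$ satisfies, for all $u\in V$,
$$\sum_{\zeta\in Z}\|G_\zeta u\|^2\le C_0\kappa\|u\|_1^2,\qquad\|S_Zu\|_{-1}\le C_0\kappa\|u\|_1, \tag{4.1}$$
$$\sum_{\zeta\in Z}\|G_\zeta u\|_{-1}^2\le o_N\kappa\|u\|_1^2,\qquad\|(S_Z+\kappa A)u\|_{-2}\le o_N\kappa\|u\|_1. \tag{4.2}$$

*Proof.* Let $\omega=\operatorname{curl}u$. The first bound in (4.1) follows from $G_\zeta u=P(\zeta\times\omega)$ and $\sum_\zeta|\zeta|^2\le C\kappa$.

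By (2.7), writing $z=z_{k,e}$,
$$\langle S_Zu,\varphi\rangle=\frac{3\kappa}{2\,\#\Lambda_N}\sum_{k,e}\operatorname{Re}\int(\bar z\times\omega)\cdot\big(z\cdot\nabla\varphi-\varphi\cdot\nabla z-i(k\cdot\varphi)z\big).$$
Outside $\Gamma_N$ the integrand is $(e\times\omega)\cdot(e\cdot\nabla\varphi)$. The term of size $N$ vanishes there because $(e\times\omega)\cdot e=0$.

The cubic symmetry of $\Lambda_N$ gives $\sum_{k,e}e\otimes e=\frac23(\#\Lambda_N)\,\mathrm{Id}$. For the standard basis $(\mathbf e_j)$ we have $\sum_j(\mathbf e_j\times\omega)\cdot\partial_j\varphi=-\omega\cdot\operatorname{curl}\varphi$. So the region outside the strip contributes exactly
$$-\kappa\int_{D\setminus\Gamma_N}\omega\cdot\operatorname{curl}\varphi .$$
In the strip, $N\le2/d$. Therefore
$$|\langle(S_Z+\kappa A)u,\varphi\rangle|\le C\kappa\int_{\Gamma_N}|\omega|\Big(|\nabla\varphi|+\frac{|\varphi|}d\Big).$$
We use Hardy's inequality $\|\varphi/d\|_{L^q}\le C\|\nabla\varphi\|_{L^q}$ on $W_0^{1,q}$. With $q=2$ it gives the second bound in (4.1). With $q=6$ it bounds the right side by $C\kappa|\Gamma_N|^{1/3}\|u\|_1\|\varphi\|_2$, which gives the second bound in (4.2).

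For bounded $\varphi\in H$ we have $(G_\zeta u,\varphi)=\int\zeta\cdot(\omega\times\varphi)$. The components of $z_{k,e}$ are combinations, with bounded constant coefficients, of the bounded functions $\chi$ and $N^{-1}\partial_j\chi$. These functions do not depend on $k$. Bessel's inequality on finitely many period cubes covering $D$ therefore gives
$$\sum_{\zeta\in Z}(G_\zeta u,\varphi)^2\le C\kappa N^{-3}\|\varphi\|_{L^\infty}^2\|u\|_1^2 .$$
Use this for the first $n$ eigenfunctions, and (4.1) for the others:
$$\sum_{\zeta\in Z}\|G_\zeta u\|_{-1}^2\le\kappa\big(C_nN^{-3}+C_0\mu_{n+1}^{-1}\big)\|u\|_1^2 .$$
Taking the infimum over $n$ finishes the proof. ∎

Fix $\delta=1/(220C_0)$. Then $Z_N^{\delta\nu}$ is $\nu$-small for all large $N$.

## 5. Raising the viscosity layer by layer

In this section $T=2$. Define
$$\mathcal N_p=\|u_0\|_{L^p(\Omega;X_p)}+\|f\|_{L^p_\Omega L^p_tV'},$$
$$\|u\|_{\rm sub}=\|u\|_{L^{10}_\Omega L^\infty_tL^4},\qquad\|u\|_{\rm crit}=\|u\|_{L^4_\Omega L^8_tL^4}+\|u\|_{L^4_\Omega L^4_tY}.$$
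By (2.4), $\|u\|_{L^8_tL^4}^2\le C\|u\|_{L^\infty_tX}\|u\|_{L^4_tV}$. So Proposition 3 gives, for $\nu$-small $Z$,
$$\|U^{\lambda_\Xi}_{\nu,\Xi\cup Z}(u_0,f)\|_{\rm crit}\le C_1\nu^{-1/8}\mathcal N_4, \tag{5.1}$$
where $C_1$ depends only on $D$.

For the next two lemmas, fix $\nu\ge1$ and a noise $\Xi$. Put $\kappa=\delta\nu$, $Z=Z_N^\kappa$, and
$$u^\lambda=U^\lambda_{\nu,\Xi\cup Z}(u_0,f),\qquad\bar u^\lambda=U^\lambda_{\nu+\kappa,\Xi}(u_0,f).$$
In these lemmas $C$ may depend on $\nu$ and $\Xi$, but not on $N$. The symbol $o(1)$ denotes a number that tends to zero as $N\to\infty$ and does not depend on $(u_0,f)$.

**Lemma 6.** For $p\in\{4,10\}$ and $\lambda\in\{0,\lambda_\Xi\}$,
$$\|u^\lambda-\bar u^\lambda\|_{L^p_\Omega L^\infty_tV'}\le o(1)\,\mathcal N_p .$$

*Proof.* Write $u=u^\lambda$. The difference $w=u-\bar u^\lambda$ starts from zero and solves
$$dw=\big[-(\nu+\kappa)Aw-\lambda w+S_\Xi w+(S_Z+\kappa A)u\big]dt+\sum_{\xi\in\Xi}G_\xi w\,dW^\xi+\sum_{\zeta\in Z}G_\zeta u\,dW^\zeta .$$
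Apply Itô's formula in $V'$ to $y=\|w\|_{-1}^2$. The viscous term is at most $-2\|w\|^2$. Lemma 2(c),(d) and (4.2) give
$$dy\le\big(-\|w\|^2+Cy+o(1)\|u\|_1^2\big)dt+d\mathcal M,$$
$$d\langle\mathcal M\rangle\le y\big(\tfrac14\|w\|^2+Cy+o(1)\|u\|_1^2\big)dt .$$
Let $m=p/2\in\{2,5\}$. Since $m-m(m-1)/8\ge1$, Itô's formula and Young's inequality give
$$dy^m+y^{m-1}\|w\|^2dt\le\big(Cy^m+o(1)\|u\|_1^p\big)dt+d\mathcal M',$$
$$d\langle\mathcal M'\rangle\le Cy^m\big(y^{m-1}\|w\|^2+y^m+o(1)\|u\|_1^p\big)dt .$$
After localization, Gronwall's lemma bounds $\mathbb E\int(y^m+y^{m-1}\|w\|^2)\,dt$ by $o(1)\,\mathbb E\int\|u\|_1^p\,dt$. BDG then gives the same bound for $\mathbb E\sup y^m$. Finally, $\mathbb E\int\|u\|_1^p\,dt\le C\mathcal N_p^p$ uniformly in $N$, by Corollary 4. ∎

**Lemma 7.** We have
$$\|u^0-\bar u^0\|_{\rm sub}\le o(1)\,\mathcal N_{10},\qquad\|u^0-\bar u^0\|_{\rm crit}\le\big(2C_1\nu^{-1/8}+o(1)\big)\mathcal N_4 .$$

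*Proof.* By Corollary 4, $u^0-\bar u^0$ is bounded by $C\mathcal N_{10}$ in $L^{10}_\Omega L^\infty_tY$. Lemma 6 and (2.5) give the first claim.

For the second, let $\lambda=\lambda_\Xi$ and
$$b=(u^0-\bar u^0)-(u^\lambda-\bar u^\lambda).$$
Lemma 6 and Corollary 4 give
$$\|b\|_{L^4_\Omega L^\infty_tV'}\le o(1)\mathcal N_4,\qquad\|b\|_{L^4_\Omega L^4_tV}\le C\mathcal N_4 .$$
Next, $u^0-u^\lambda=U^\lambda_{\nu,\Xi\cup Z}(0,\lambda u^0)$. Hence (3.7) with $p=10$ gives
$$\|u^0-u^\lambda\|_{L^4_\Omega L^\infty_tY}\le C\|u^0\|_{L^4_\Omega L^\infty_tV'}\le C\mathcal N_4 .$$
The same bound holds for $\bar u^0-\bar u^\lambda$, and so for $b$. The two inequalities in (2.5) now yield $\|b\|_{\rm crit}\le o(1)\mathcal N_4$. Finally, (5.1) applies to both $u^\lambda$ and $\bar u^\lambda$. ∎

**Proposition 8.** There is $C_*\ge1$, depending only on $D$, with the following property. For every $\theta\in(0,1)$ there is a noise $\Xi$ such that $u=U^0_{1,\Xi}(u_0,f)$ satisfies, for all data,
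$$\|u\|_{\rm sub}\le C_*\|u_0\|_{L^{10}(\Omega;Y)}+\theta\|f\|_{L^{10}_\Omega L^{10}_tV'}, \tag{5.2}$$
$$\|u\|_{\rm crit}\le C_*\mathcal N_4 . \tag{5.3}$$

*Proof.* Put $\nu_j=(1+\delta)^j$. Let $\Xi_n=\emptyset$ and $u_{(n)}=U^0_{\nu_n,\emptyset}(u_0,f)$. Since $\lambda_\emptyset=0$, (3.1) and (5.1) give
$$\|u_{(n)}\|_{\rm sub}\le C_2\big(\|u_0\|_{L^{10}(\Omega;Y)}+\nu_n^{-9/10}\|f\|_{L^{10}_\Omega L^{10}_tV'}\big),\qquad\|u_{(n)}\|_{\rm crit}\le C_1\mathcal N_4,$$
with $C_2$ depending only on $D$. Choose $n\ge1$ with $C_2\nu_n^{-9/10}\le\theta/2$.

For $j=n-1,\dots,0$, define successively
$$\Xi_j=\Xi_{j+1}\cup Z_{N_j}^{\delta\nu_j},\qquad u_{(j)}=U^0_{\nu_j,\Xi_j}(u_0,f).$$
By Lemma 7 we can choose $N_j$, independently of the data, so that
$$\|u_{(j)}-u_{(j+1)}\|_{\rm sub}\le\frac\theta{2n}\mathcal N_{10},\qquad\|u_{(j)}-u_{(j+1)}\|_{\rm crit}\le3C_1\nu_j^{-1/8}\mathcal N_4 .$$
These estimates hold on every stochastic basis. In particular, $f$ may depend on the Brownian motions of layers chosen later.

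Take $\Xi=\Xi_0$ and sum over $j$. The series $\sum_{j\ge0}\nu_j^{-1/8}$ converges, and its sum depends only on $D$. ∎

## 6. Proof of Theorem A

Let $\nu=1$ and $U=U^0_{1,\Xi}$.

**Uniqueness.** Let $u,v$ be two solutions and $w=u-v$. By (2.1), (2.8) and Itô's formula, for large $C$ the process
$$\|w(t)\|^2\exp\Big(-C\int_0^t\big(1+\|u\|_{L^4}^8+\|v\|_{L^4}^8\big)\,dt'\Big)$$
is a nonnegative local supermartingale on the common interval. It starts at zero, so it vanishes. Together with (1.3), this proves the uniqueness assertions.

**Existence.** Fix $T,M\in\mathbb N$. Put
$$\pi_Mu=\min\Big(1,\frac M{\|u\|_{L^4}}\Big)u,\qquad y_u(t)=\big\|(\|u\|_{L^4}-M)_+\big\|_{L^8(0,t)}. \tag{6.1}$$
Note that $y_u(t)=\|u-\pi_Mu\|_{L^8(0,t;L^4)}$. Let $\phi(r)=\min(1,(2-r)_+)$. Using a cutoff of the type introduced in [7], define
$$\Theta u=\pi_Mu+\phi(y_u/\eta)\,(u-\pi_Mu).$$
Then
$$\|\Theta u\|_{L^4}\le\min(\|u\|_{L^4},\,M+h_u)\quad\text{for some }h_u\ge0\text{ with }\|h_u\|_{L^8(0,T)}\le2\eta .$$

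The map $\Theta$ is $11$-Lipschitz on each $L^8(0,t;L^4)$. Indeed, $\pi_M$ is $2$-Lipschitz, so it suffices to show that $z\mapsto\phi_zz$ is $3$-Lipschitz, where $\phi_z=\phi(\|z\|_{L^8(0,\cdot;L^4)}/\eta)$. Suppose $\phi_z$ vanishes no later than $\phi_{z'}$, and write
$$\phi_zz-\phi_{z'}z'=\phi_z(z-z')+(\phi_z-\phi_{z'})z' .$$
We have $|\phi_z-\phi_{z'}|\le\eta^{-1}\|z-z'\|_{L^8(0,t;L^4)}$, and $z'$ has norm at most $2\eta$ on the support of this difference. This proves the claim.

Let $F(u)=g-B(\Theta u,\Theta u)$. For any $\ell>0$, (2.1) and Hölder's inequality give
$$\|F(u)-F(v)\|_{L^4(0,t;V')}\le C(\eta+M\ell^{1/8})\|u-v\|_{L^8(0,t;L^4)}+CMT^{1/8}\|u-v\|_{L^8(0,(t-\ell)_+;L^4)} .$$
By Corollary 4 and (2.4), $U$ is bounded from $X\times L^4_\Omega L^4_tV'$ to $L^4_\Omega L^8_tL^4$, uniformly over intervals $[0,t]\subset[0,T]$. Choose $\eta=\eta(T,\Xi)$ small, independently of $M$. Then choose $\ell$ small and $\beta$ large. The map $u\mapsto U(u_0,F(u))$ becomes a contraction on progressive processes for the norm
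$$\sup_{t\le T}\mathrm e^{-\beta t}\|u\|_{L^4(\Omega;L^8(0,t;L^4))}.$$
Its fixed point solves (1.2) up to $\tau_{T,M}=T\wedge\inf\{t:y_u(t)\ge\eta\}$.

By uniqueness, these solutions patch together up to $\tau=\sup_{T,M}\tau_{T,M}$. On $\{\tau<T\}$ we have $\|(\|u\|_{L^4}-M)_+\|_{L^8(0,\tau)}\ge\eta(T,\Xi)$ for every $M$. By dominated convergence, this forces (1.3).

**Higher integrability.** Let $u^n$ be the Picard iterates, started from zero. They are bounded in $L^4_\Omega L^8_tL^4$, and
$$tu^{n+1}=U\big(0,\ tF(u^n)+u^{n+1}\big),\qquad\|tF(u^n)\|_{-1}\le T\|g\|_{-1}+(M+h_{u^n})\|tu^n\|_{L^4}.$$
By (2.4), $L^\infty_tX_6\cap L^6_tV\subset L^{24}_tL^4$. Put $x_n=\|tu^n\|_{L^4_\Omega L^{24}_tL^4}$. Since $\frac16=\frac18+\frac1{24}$, (3.7) with $p=6$ gives
$$x_{n+1}\le C+C_{\Xi,T}\,\eta\,x_n,$$
with $C$ independent of $n$. For $\eta$ small, $(x_n)$ is bounded. So the fixed point satisfies $tu\in L^{24}_tL^4$ almost surely.

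It follows that $t^2u=U(0,t^2F(u)+2tu)$ has a force in $L^{10}_tV'$ almost surely. Corollary 4 shows that the maximal solution satisfies
$$u\in L^\infty_{\rm loc}((0,\tau);L^4)\cap L^{10}_{\rm loc}((0,\tau);V). \tag{6.2}$$

**Interior smoothness.** Let $g$ be smooth. Since $\operatorname{curl}G_\xi=L_\xi\operatorname{curl}$, the vorticity satisfies, in distributions,
$$d\omega=\Big[\Delta\omega+\frac12\sum_\xi L_\xi^2\omega+\operatorname{curl}\big(g-\operatorname{div}(u\otimes u)\big)\Big]dt+\sum_\xi L_\xi\omega\,dW^\xi . \tag{6.3}$$
On $\mathbb R^3$ or $\mathbb T^3$, the operator $L_\xi$ is skew-symmetric on each $H^r$, $r\in\mathbb R$, up to a bounded operator. So the linear part of (6.3) is coercive on $H^{r+1}\subset H^r\subset H^{r-1}$. By the variational theorem, zero initial data, a drift source in $L^2_tH^{r-1}$ and noise sources in $L^2_tH^r$ give a unique solution in $L^2_tH^{r+1}\cap C_tH^r$.

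Suppose $u\in L^2_{\rm loc}((0,\tau);H^{a+1}_{\rm loc})$, which holds for $a=0$. The fractional Leibniz rule [12] and Sobolev embedding give
$$\|v\otimes v\|_{H^{a+1/4}}\le C\|v\|_{L^4}\|v\|_{H^{a+1/4,4}}\le C\|v\|_{L^4}\|v\|_{H^{a+1}} .$$
Let $\psi\in C_c^\infty((0,\infty)\times D)$. By (6.2), $\psi\omega$ solves the linear system with a drift source in $L^2_tH^{a-7/4}$ and noise sources in $L^2_tH^a$, after localization by stopping times. Existence for $r=a-\frac34$ and uniqueness for $r=a-1$ give
$$\psi\omega\in L^2_tH^{a+1/4}\cap C_tH^{a-3/4}.$$
Since $-\Delta u=\operatorname{curl}\omega$, the hypothesis holds with $a+\frac14$ in place of $a$. Iterating gives $u\in C((0,\tau);C^\infty(D))$.

**Continuity in $V$.** The noise fields have compact support. So $G_\xi u$ is now continuous in $H\cap H^1$, and $S_\Xi u$ is continuous in $H$. Write (1.2) in mild form from any positive time.

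By (6.2), $\|B(u,u)\|_{-1/2}\le C\|u\|_1^2$ lies in $L^5_{\rm loc}$. Also $\|\mathrm e^{-tA}\|_{H_{-1/2}\to V}\le Ct^{-3/4}$, which lies in $L^{5/4}(0,T)$. Hence the deterministic convolution is continuous in $V$.

Taking $\varphi=\mathrm e^{-2tA}w$ in (2.2) gives $\|\mathrm e^{-tA}w\|_1\le Ct^{-3/8}\|w\|_{H^1}$ for $w\in H\cap H^1$. Since $3/8<1/2$, the factorization method [8, §5.3], with any exponent in $(0,1/8)$, shows that the stochastic convolution is continuous in $V$. ∎

## 7. Proof of Theorem B

Let $\nu=1$, assume $t_0\le1$, and put $\varepsilon'=\varepsilon/4$. Take $\Xi$ from Proposition 8 and write $U=U^0_{1,\Xi}$. The parameter $\theta$ is chosen last. All other constants below are independent of $\theta$, $u_0$ and $g$.

**Step 1: the solution enters a fixed ball of $Y$.** We use a splitting in the manner of Calderón [6]. Let $\eta=\varepsilon'/(5C_*)$. By Lemma 1 there is $R_1$ such that each $u_0\in\mathcal K$ can be written as
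$$u_0=a_0+b_0,\qquad\|a_0\|_X\le\eta^2,\qquad\|b_0\|_Y\le R_1 .$$
Put $M=(C_*R_1+1)/\varepsilon'$. With $y_u$ as in (6.1), let
$$\sigma=2\wedge\inf\{t<\tau:y_u(t)\ge\eta\}.$$
By (1.3), $\sigma<\tau$. On $[0,2]$ define
$$f_a=-\mathbf 1_{\{t\le\sigma,\ \|u\|_{L^4}>2M\}}B(u,u),\qquad f_b=g-\mathbf 1_{\{t\le\sigma,\ \|u\|_{L^4}\le2M\}}B(u,u).$$
By (2.1), almost surely
$$\|f_a\|_{L^4_tV'}\le4\eta^2,\qquad\|f_b\|_{L^{10}_tV'}\le R+5M^2 .$$
Let $a=U(a_0,f_a)$ and $b=U(b_0,f_b)$. Then $u=a+b$ on $[0,\sigma]$. If
$$\theta(R+5M^2)\le1, \tag{7.1}$$
Proposition 8 gives $\|a\|_{\rm crit}\le5C_*\eta^2$ and $\|b\|_{\rm sub}\le C_*R_1+1$. By Markov's inequality, with probability at least $1-2\varepsilon'$,
$$\|a\|_{L^8_tL^4}<\eta\qquad\text{and}\qquad\|b\|_{L^\infty_tL^4}\le M .$$
On this event $y_u(\sigma)<\eta$, and so $\sigma=2$.

By (5.3), $\|a+b\|_{\rm crit}$ is bounded independently of $\theta$. Hence there is $R_2$ such that, with probability at least $1-\varepsilon'$,
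$$\|a+b\|_{L^4(0,2;Y)}<R_2(t_0/2)^{1/4}.$$
Define
$$\rho=(t_0/2)\wedge\inf\{t:\|(a+b)(t)\|_Y\le R_2\}.$$
This is a stopping time, because $a+b$ is continuous in $H$ and closed balls of $Y$ are closed in $H$. The event
$$\Omega_0=\{\rho<\sigma,\ \|u(\rho)\|_Y\le R_2\}\in\mathcal F_\rho$$
has probability at least $1-3\varepsilon'$.

**Step 2: from that ball, the solution is global.** Put $M_2=(2C_*R_2+2)/\varepsilon'$. Choose $\beta_*>0$ so that
$$M_2\,\mathrm e^{-\beta_*(t-t_0/2)}\le \mathrm e^{-\gamma t}\qquad\text{for all }t\ge t_0 .$$
Let $\beta=\beta_*$ if $g=0$, and $\beta=0$ otherwise.

Shift the filtration and the Brownian motions by $\rho$. With $\pi=\pi_{M_2}$, solve
$$v=U\big(\mathbf 1_{\Omega_0}u(\rho),F\big),\qquad F(t)=g(\rho+t)+\beta\,\pi v-\mathrm e^{-\beta t}B(\pi v,\pi v).$$
The nonlinearity is bounded and globally Lipschitz from $L^4$ to $V'$, so $v$ exists for all time. By Corollary 4 and (2.5), $v$ is continuous in $L^4$, and the numbers
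$$m_j=\|v\|_{L^{10}(\Omega;L^\infty(j,j+1;L^4))}$$
are finite. Let $g_j=\|g(\rho+\cdot)\|_{L^{10}(\Omega\times(j,j+1);V')}$, so that $\|(g_j)\|_{\ell^{10}}\le R$. With $C_3=M_2+C(\beta_*+1)$ we have
$$\|F(t)\|_{-1}+\|v(t)\|_{-1}\le\|g(\rho+t)\|_{-1}+C_3\|v(t)\|_{L^4}.$$

Applying (5.2) with the force $F\mathbf 1_{[0,1]}$ gives
$$m_0\le C_*R_2+\theta(C_3m_0+g_0).$$
For $j\ge1$, let $\psi_j(t)=\min(t-j+1,1)$ on $[j-1,j+1]$. On this interval $\psi_jv$ solves the linear equation with zero initial value and force $\psi_jF+\psi_j'v$. So (5.2) gives
$$m_j\le\theta\big(C_3(m_{j-1}+m_j)+g_{j-1}+g_j\big).$$
Taking $\ell^{10}$ norms over $0\le j\le n$,
$$\|(m_j)_{j\le n}\|_{\ell^{10}}\le C_*R_2+2\theta\big(C_3\|(m_j)_{j\le n}\|_{\ell^{10}}+R\big).$$

Now fix $\theta$ so that (7.1) holds, $4\theta C_3\le1$ and $2\theta R\le1$. Absorbing and letting $n\to\infty$, we obtain
$$\mathbb E\sup_{t\ge0}\|v(t)\|_{L^4}\le\|(m_j)\|_{\ell^{10}}\le2C_*R_2+2 .$$
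So the event $\Omega_1=\{\sup_t\|v(t)\|_{L^4}<M_2\}$ has probability at least $1-\varepsilon'$.

On $\Omega_0$, the process $\mathrm e^{-\beta(t-\rho)}v(t-\rho)$ continues $u|_{[0,\rho]}$ as a solution of (1.2) until $\|v\|_{L^4}$ reaches $M_2$. By Theorem A, on $\Omega_0\cap\Omega_1$ we have $\tau=\infty$ and
$$\|u(t)\|_{L^4}\le M_2\,\mathrm e^{-\beta(t-t_0/2)}\qquad(t\ge t_0).$$
Since $\mathbb P(\Omega_0\cap\Omega_1)\ge1-\varepsilon$, both assertions follow. ∎

## 8. Pure transport noise

Let $\tilde Gu=-P(\xi\cdot\nabla u)$ be the noise operator for $\alpha=0$, and keep $G,L,\mathcal R$ as in Section 2. The form of the noise entered the proofs only through (2.8), Lemma 2, Lemma 5 and (6.3). We check each for $\tilde G$.

We have $\langle\tilde Gu,\varphi\rangle=-(u,\tilde G\varphi)$, so the left side of (2.8) vanishes. Moreover
$$\tilde G=G+K_1=L+K_2,\qquad K_1u=P\sum_ju^j\nabla\xi^j,\qquad K_2u=-P(u\cdot\nabla\xi).$$
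Both $K_i$ are bounded on $H$ and from $V$ to $H\cap H^1$.

**Lemma 2.** Part (a) follows from $\tilde G=G+K_1$. The expression in (b) equals
$$(\tilde Gu,\ [Q,L]u+QK_2u-K_2Qu).$$
The first two terms are bounded as before, and $\|Qu\|\le s^{-1/2}\|u\|_1$.

The operator $K_1:H\to V'$ is compact, so $\|K_1(1-P_n)\|_{H\to V'}\to0$. Hence
$$\|K_1w\|_{-1}\le\eta\|w\|+C_\eta\|w\|_{-1},$$
which gives (d). With $\psi=A^{-1}w$, the left side of (c) equals $(\tilde Gw,h)=(w,\xi\cdot\nabla h)$, where
$$h=-A^{-1}\mathcal R\psi+A^{-1}K_1w-K_2\psi .$$
Since $\|h\|_{H^1}\le C(\|w\|_{-1}+\|K_1w\|_{-1})$, part (c) follows.

**Lemma 5.** Replace $3\kappa$ by $5\kappa$ in the definition of $Z_N^\kappa$. Both bounds in (4.1) follow from $\sum_\zeta|\zeta|^2\le C\kappa$ and
$$\langle S_Zu,\varphi\rangle=-\frac12\sum_{\zeta\in Z}\big(\zeta\cdot\nabla u,\ P(\zeta\cdot\nabla\varphi)\big).$$
The Bessel argument is unchanged, with $(\partial_ju\cdot\varphi)_j$ in place of $\omega\times\varphi$.

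It remains to prove the second bound in (4.2). Fix $\varphi\in\mathcal V$, and take $N$ so large that its support avoids $\Gamma_N$. Put $h=e\cdot\nabla\varphi$ and $T_k=\mathrm{Id}-k\otimes k/|k|^2$. In $L^2$,
$$\mathrm e^{ik\cdot x}T_kh=\operatorname{curl}\Big(i\,\frac{k\times h}{|k|^2}\mathrm e^{ik\cdot x}\Big)+O(N^{-1}),$$
$$\mathrm e^{ik\cdot x}(h-T_kh)=\nabla\Big(-i\,\frac{k\cdot h}{|k|^2}\mathrm e^{ik\cdot x}\Big)+O(N^{-1}).$$
Thus $P(\zeta_{k,e}\cdot\nabla\varphi)=\mathrm e^{ik\cdot x}T_kh+O(N^{-1})$. Summing over repeated indices,
$$\langle S_Zu,\varphi\rangle=-\frac{5\kappa}{2\,\#\Lambda_N}\sum_k(T_k)_{ab}(T_k)_{ij}\int\partial_au^i\,\partial_b\varphi^j+O_\varphi\big(\kappa N^{-1}\|u\|_1\big).$$
The average of $(T_k)_{ab}(T_k)_{ij}$ over $\Lambda_N$ converges to its spherical average,
$$\tfrac25\delta_{ab}\delta_{ij}+\tfrac1{15}(\delta_{ai}\delta_{bj}+\delta_{aj}\delta_{bi}).$$
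The last two terms contribute zero, because $u$ and $\varphi$ are divergence-free. Therefore
$$\kappa^{-1}\sup_{\|u\|_1\le1}|\langle(S_Z+\kappa A)u,\varphi\rangle|\longrightarrow0 .$$
By (4.1) and density, this convergence is uniform for $\varphi$ in compact subsets of $V$. The unit ball of $H_2$ is such a set, which proves (4.2).

**The vorticity equation.** Since $\operatorname{curl}\tilde G=L\operatorname{curl}+\operatorname{curl}K_1$, equation (6.3) acquires the noise terms $\operatorname{curl}K_1u$ and the drift terms $\frac12(L\operatorname{curl}K_1u+\operatorname{curl}K_1\tilde Gu)$. If $u\in L^2_tH^{a+1}_{\rm loc}$, these lie in $L^2_tH^a$ and $L^2_tH^{a-1}$ respectively. They are admissible sources in the bootstrap of Section 6.

This proves Theorems A and B for $\alpha=0$. ∎

## References

1. A. Agresti, *Global smooth solutions by transport noise of 3D Navier–Stokes equations with small hyperviscosity*, arXiv:2406.09267.
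2. A. Agresti, *On the absence of blow-up in the 3D Navier–Stokes equations with transport noise*, arXiv:2607.15140.
3. A. Agresti, F. Butori, E. Luongo, *Global smooth solutions by high mode Lie-Transport noise for logarithmically hyperdissipative Navier–Stokes equations*, arXiv:2606.28575.
4. A. Agresti, M. Veraar, *Nonlinear SPDEs and maximal regularity: an extended survey*, arXiv:2501.18561.
5. S. Armstrong, V. Vicol, *Anomalous diffusion by fractal homogenization*, Ann. PDE 11 (2025).
6. C. P. Calderón, *Existence of weak solutions for the Navier–Stokes equations with initial data in $L^p$*, Trans. Amer. Math. Soc. 318 (1990).
7. A. de Bouard, A. Debussche, *A stochastic nonlinear Schrödinger equation with multiplicative noise*, Comm. Math. Phys. 205 (1999).
8. G. Da Prato, J. Zabczyk, *Stochastic Equations in Infinite Dimensions*, 2nd ed., Cambridge University Press, 2014.
9. F. Flandoli, D. Luo, *High mode transport noise improves vorticity blow-up control in 3D Navier–Stokes equations*, Probab. Theory Related Fields 180 (2021), 309–363.
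10. L. Galeati, *On the convergence of stochastic transport equations to a deterministic parabolic one*, Stoch. Partial Differ. Equ. Anal. Comput. 8 (2020).
11. D. Goodair, D. Crisan, *On the Navier–Stokes equations with stochastic Lie transport*, arXiv preprint, November 2022.
12. L. Grafakos, S. Oh, *The Kato–Ponce inequality*, Comm. Partial Differential Equations 39 (2014).
13. D. D. Holm, *Variational principles for stochastic fluid dynamics*, Proc. R. Soc. A 471 (2015).
14. W. Liu, M. Röckner, *Stochastic Partial Differential Equations: An Introduction*, Springer, 2015.
15. R. Temam, *Navier–Stokes Equations: Theory and Numerical Analysis*, AMS Chelsea, 2001.
16. M. Zhao, *Delayed blow-up by transport noise for the 3D Navier–Stokes equation with Navier-slip boundary conditions*, arXiv:2606.19060.
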